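\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bU}{\mathbf U}
\newcommand{\bQ}{\mathbf Q}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Multi-fluid Euler-Maxwell equations without relaxation]
{Asymptotic stability of stationary solutions to the multi-fluid
Euler-Maxwell equations without relaxation}
\author{Claude}
\date{Autonomous unpublished manuscript}

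\begin{abstract}
We study the compressible Euler-Maxwell equations in three dimensions for
electrons and any number of mobile ion species, with a nonconstant
background charge and no dissipation. When the background is a small
short-range perturbation of a constant, we prove that the stationary
solution is asymptotically stable: small irrotational perturbations remain
smooth for all time and scatter. Masses, nonzero charges and pressure laws
are arbitrary, provided that the species have distinct sound speeds, a
condition that cannot be dropped. This extends the two-fluid global
regularity theorem of Guo, Ionescu and Pausader to nonconstant equilibria
and to any number of species. The proof combines local energy decay with
dispersion in the radial variable, and uses neither normal forms nor an
analysis of resonances.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A plasma made of electrons and of one or more kinds of mobile ions, moving
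through a fixed distribution of charge $n_b(x)$, is governed by the
multi-fluid Euler-Maxwell equations. This paper treats these equations for
$J$ species, with no relaxation or viscosity:
\begin{equation}\label{EM}
\left\{\begin{aligned}
&\pa_t n_j+\na\cdot(n_ju_j)=0,\\
&\pa_t u_j+u_j\cdot\na u_j+\frac1{n_j}\na p_j(n_j)=q_j(E+u_j\times B),
   \qquad 1\le j\le J,\\
&\pa_tE-\na\times B=-\sum_j M_jq_jn_ju_j,\\
&\pa_tB+\na\times E=0,\\
&\na\cdot E=n_b(x)+\sum_jM_jq_jn_j,\qquad \na\cdot B=0 .
\end{aligned}\right.
\end{equation}
Here $x\in\R^3$, $n_j>0$ is the density of species $j$ divided by its value
at infinity, and $u_j$ is its velocity. The constant $M_j>0$ is its mass
density at infinity, and $q_j\neq0$ is its ratio of charge to mass. The
pressure laws are smooth with $p_j'>0$. The enthalpies and the sound speeds
at infinity are
\[
h_j(n)=\int_1^n\frac{p_j'(y)}{y}\,dy,\qquad c_j=\sqrt{p_j'(1)} .
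\]
The plasma is neutral at infinity, that is,
$n_b(x)\to n_\infty:=-\sum_jM_jq_j$ as $|x|\to\infty$.

We prescribe data
\begin{equation}\label{data}
[n_j,u_j,E,B]|_{t=0}=[n_{j,0},u_{j,0},E_0,B_0]
\end{equation}
that satisfy
\begin{equation}\label{compat}
\na\cdot E_0=n_b+\sum_jM_jq_jn_{j,0},\qquad
\na\times u_{j,0}+q_jB_0=0\quad(1\le j\le J).
\end{equation}
The second condition is the usual irrotationality assumption for a plasma,
and it implies $\na\cdot B_0=0$. It is preserved in time, because
$\varpi_j=\na\times u_j+q_jB$ solves
$\pa_t\varpi_j+\na\times(\varpi_j\times u_j)=0$.

The states at rest with $B=0$ are the solutions of
\begin{equation}\label{stat}
\na h_j(n_{j,st})=q_jE_{st},\qquad
\na\cdot E_{st}=n_b+\sum_jM_jq_jn_{j,st}.
\end{equation}
To measure them and their perturbations we use translations and rotations,
\[
Z\in\{\pa_1,\pa_2,\pa_3,\Omega_1,\Omega_2,\Omega_3\}.
\]
On scalars $\Omega_k=(\mathbf e_k\times x)\cdot\na$. On vector fields
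$\Omega_kv=(\mathbf e_k\times x)\cdot\na v-\mathbf e_k\times v$, so that $Z$
commutes with gradient, divergence and curl. We write $Z^\al$ for a product
of $|\al|$ of these operators. For $0<s\le\frac18$, set
\[
\|f\|_{W^m_s}=\sum_{|\al|\le m}\|\jx^{2+2s}Z^\al f\|_{L^\infty},
\qquad \jx=(1+|x|^2)^{1/2}.
\]

\begin{theorem}\label{thm:stat}
Let $m\ge0$ be an integer and let $\|n_b-n_\infty\|_{W^m_s}$ be sufficiently
small. Then \eqref{stat} has exactly one solution for which $n_{j,st}-1$ and
$E_{st}$ are small in $W^m_s$, and
\[
\sum_j\|n_{j,st}-1\|_{W^m_s}+\|E_{st}\|_{W^m_s}\le C\|n_b-n_\infty\|_{W^m_s}.
\]
\end{theorem}

The stability of such states has been studied mainly in the presence of a
relaxation term $-\nu u_j$ in the momentum equations. For a constant
background, global existence and decay were obtained by Duan \cite{Duan} and
Ueda-Wang-Kawashima \cite{UWK} for one fluid, and by Duan-Liu-Zhu \cite{DLZ}
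for two. Liu and Zhu \cite{LZ}, whose paper is our starting point, treated
one fluid ($J=1$, $M_1=1$, $q_1=-1$) over a nonconstant background close to
a constant. Peng \cite{Peng} and Feng-Peng-Wang \cite{FPW} treated
nonconstant periodic equilibria for one and two fluids. All these proofs
rest on the dissipation provided by $\nu>0$.

Without relaxation, only dispersion can prevent shocks. Guo \cite{Guo} and
Guo-Pausader \cite{GP} showed that it does so for the electron and ion
Euler-Poisson systems, and Germain-Masmoudi-Pausader \cite{GMP} allowed a
net charge in the electron case. The one-fluid Euler-Maxwell system was
solved by Germain-Masmoudi \cite{GM} and Ionescu-Pausader \cite{IP}, and in
two dimensions by Deng-Ionescu-Pausader \cite{DIP}. The closest earlier
result is that of Guo-Ionescu-Pausader \cite{GIP}. They proved global
regularity for the two-fluid system, for small localized irrotational data
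and parameters in a physical range. Lower bounds for the lifespan in the
presence of vorticity are given in \cite{IL,Sun}.

All the works in the last paragraph concern a constant equilibrium. They
rely on the Fourier transform and on precise information about the resonances
of the linear dispersion relations. A nonconstant background destroys
translation invariance, and it is not harmless: for a pressureless plasma,
Rozanova \cite{Roz} showed that a variable background makes small
oscillations blow up. To our knowledge, the stability of nonconstant
equilibria of the two-fluid system without dissipation has remained open. So
has global regularity for three or more species, even when $n_b$ is constant.
Our main theorem settles both questions for small short-range backgrounds.

Let $P_\la$, $\la\in2^\Z$, be radial Littlewood-Paley projections onto
$\la/2\le|\xi|\le2\la$. For an integer $N$, define
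\[
\|U\|_{\cH}=\sum_{|\al|\le N}\|Z^\al U\|_{H^1},\qquad
\|U\|_{\cB}=\sum_{|\al|\le N}\sup_{\la<1}\la^{-s}\|P_\la Z^\al U\|_{L^2}.
\]
The perturbation is
\[
U=[\rho,u,\bar E,B],\qquad \rho=(n_j-n_{j,st})_j,\quad u=(u_j)_j,\quad
\bar E=E-E_{st}.
\]

\begin{theorem}\label{thm:main}
Assume that $c_1,\dots,c_J$ are pairwise distinct. Let $N\ge16$ and
$0<s\le\frac18$. There are $\delta_0>0$, $C>0$ and $\ell_1<\infty$ such that
the following holds. If \eqref{compat} is satisfied and
\[
\delta:=\|n_b-n_\infty\|_{W^{N+2}_s}\le\delta_0,\qquad
\varepsilon_0:=\|U_0\|_{\cH}+\|U_0\|_{\cB}\le\delta_0,
\]
then \eqref{EM}-\eqref{data} has a unique global solution with
$U\in C(\R;\cH)$, and
\begin{equation}\label{main1}
\sup_{t\in\R}\big(\|U(t)\|_\cH+\|U(t)\|_\cB\big)\le C\varepsilon_0 .
\end{equation}
The perturbation decays in the sense that
\begin{equation}\label{main2}
\sum_{|\al|\le N}\|\jx^{-1}Z^\al U\|_{L^2(\R;L^2)}
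+\sum_{|\al|\le N/2}\|\jx Z^\al U\|_{L^{\ell_1}(\R;L^\infty)}\le C\varepsilon_0,
\end{equation}
\begin{equation}\label{main3}
\lim_{|t|\to\infty}\sum_{|\al|\le N/2}\|\jx Z^\al U(t)\|_{L^\infty}=0 .
\end{equation}
Moreover, there are solutions $U^\pm$ of the linearization of \eqref{EM} at
the constant state $[1,0,0,0]$ such that
\begin{equation}\label{main4}
\lim_{t\to\pm\infty}\sum_{|\al|\le N}\|Z^\al(U-U^\pm)(t)\|_{L^2}=0 .
\end{equation}
\end{theorem}

We comment on the hypotheses.

(i) Apart from $c_j\ne c_k$, the parameters are unrestricted. This condition
cannot be omitted. Take $J=2$, $M_1=M_2$, $q_1=-q_2$, $p_1=p_2=n^\gamma$ with
$\gamma>1$, and $n_b=0$. Any solution $(n,u)$ of the compressible Euler
equations gives a solution of \eqref{EM} with $n_1=n_2=n$, $u_1=u_2=u$ and
$E=B=0$. By Sideris \cite{Sid}, there are arbitrarily small smooth radial
perturbations with compact support for which it blows up.

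(ii) The background only has to decay slightly faster than $|x|^{-2}$. With
slower decay, arbitrarily small backgrounds can trap linear waves; see the
end of Section \ref{sec2}. We do not treat large backgrounds.

(iii) By Bernstein's inequality,
$\|U\|_\cB\ls\sum_{|\al|\le N}\|Z^\al U\|_{L^p}$ with $1/p=1/2+s/3$, and $p$
may be arbitrarily close to $2$. In particular $\bar E_0$ may have a Coulomb
tail, so the perturbation may carry a net charge. Unlike \cite{GIP}, we
require angular regularity but no radial moments. The linear flow is
uniformly bounded on $\cH\cap\cB$ in both time directions. For this reason
the decay is measured by time integrals, and not by pointwise rates as in
\cite{GIP,LZ}.

The idea of the proof is as follows. A wave with angular regularity behaves
like $|x|^{-1}$ times a wave in the single variable $|x|$. Local energy
estimates then control a quadratic term up to the divergent integral
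$\int d|x|/|x|$. For the wave equation this is the logarithm behind almost
global existence. The method using only translations, rotations and local
energy in that setting is due to Keel-Smith-Sogge \cite{KSS}, and our
quasilinear estimate follows Metcalfe-Sogge \cite{MS}. In a plasma with
distinct sound speeds, every linear mode also disperses in the radial
variable. This gains a small power of $|x|$ and makes the integral converge.
That angular regularity improves space-time estimates is known from the work
of Sterbenz \cite{Ster}, and was used for the Zakharov system by
Guo-Lee-Nakanishi-Wang \cite{GLNW}. Rotations were used for systems with
several speeds in \cite{Deng,DIP,IL}.

The main difficulty comes from the mobile ions. Their acoustic modes have no
mass gap, their dispersion degenerates at frequency zero, and they have
inflection points. At low frequency they also couple to the slow plasma
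oscillations with no gain of a derivative. We show that any power gain in
$|x|$ suffices, however large the accompanying polynomial loss in frequency.
The argument uses the $\cB$ norm and the fact that the densities obey a
better local energy estimate than the other unknowns. No information on
resonances is needed, which is why the number of species plays no role. The
background produces only localized linear terms, and the same local energy
norms absorb them.

We fix some notation. The symbol $A\ls A'$ means $A\le CA'$, where $C$
depends only on $N$, $s$ and the parameters of \eqref{EM}, and never on the
time interval. We write $A\sim A'$ if $A\ls A'\ls A$. The $L^2(\R^3)$ norm
is $\|\cdot\|$, and $L^aL^b=L^a([0,T];L^b(\R^3))$. We put
$\pa=(\pa_t,\na)$. The ball of radius $R$ about the origin is $B_R$. We set
$A_1=B_2$ and $A_R=B_{2R}\setminus B_R$ for dyadic $R\ge2$. For
$\la\in\mathbb D=\{1,\frac12,\frac14,\dots\}$ we write
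\[
f_\la=P_\la f\quad(\la<1),\qquad f_1=\sum_{\mu\ge1}P_\mu f .
\]
Multipliers with $|\pa^\al m(\xi)|\ls|\xi|^{-|\al|}$ are bounded on
$L^2(\jx^a dx)$ for $|a|<3$, since these are $A_2$ weights
\cite[Chapter V]{Stein}. We use this fact without further comment.

Section \ref{sec2} constructs the stationary solution. Section \ref{sec3}
contains the linear, bilinear and a priori estimates, and proves global
existence. Section \ref{sec4} derives decay and scattering.

\section{Existence of the stationary solution}\label{sec2}

For a solution of \eqref{stat} with $n_{j,st}\to1$ at infinity, the functions
$h_j(n_{j,st})/q_j$ have the same gradient and vanish at infinity. They are
therefore equal to a single function $\Phi$, with $E_{st}=\na\Phi$. Thus
\eqref{stat} is equivalent to
\begin{equation}\label{ell}
\Delta\Phi=n_b+\sum_jM_jq_jh_j^{-1}(q_j\Phi)
=(n_b-n_\infty)+\kappa^2\Phi+g(\Phi).
\end{equation}
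Here $\kappa^2=\sum_jM_jq_j^2/c_j^2>0$, and $g$ is smooth near $0$ with
$g(0)=g'(0)=0$. As in \cite{LZ}, we solve
\[
\Phi=-\mathcal G*\big(n_b-n_\infty+g(\Phi)\big),\qquad
\mathcal G(x)=\frac{e^{-\kappa|x|}}{4\pi|x|},
\]
by contraction.

Convolution with the radial function $\mathcal G$ commutes with every $Z$.
Also $\jx\le2\langle x-y\rangle\langle y\rangle$, and
$\jx^3(\mathcal G+|\na\mathcal G|)$ is integrable. Hence
\[
\|\mathcal G*f\|_{W^m_s}+\|\na\mathcal G*f\|_{W^m_s}\ls\|f\|_{W^m_s}.
\]
For $\Phi,\Phi'$ in a small ball of $W^m_s$, the chain rule gives
\[
\|g(\Phi)-g(\Phi')\|_{W^m_s}\ls
\big(\|\Phi\|_{W^m_s}+\|\Phi'\|_{W^m_s}\big)\|\Phi-\Phi'\|_{W^m_s}.
\]
So there is a unique small fixed point, and
$\|\Phi\|_{W^m_s}+\|\na\Phi\|_{W^m_s}\ls\|n_b-n_\infty\|_{W^m_s}$. Theorem
\ref{thm:stat} follows, with $n_{j,st}=h_j^{-1}(q_j\Phi)$. \qed

\medskip
\noindent\textbf{Remark.} Suppose that $\Phi$ is radial, and put
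$\omega^2(x)=\sum_jM_jq_j^2n_{j,st}(x)$. Consider fields of the form
$\mathbf A=f(t,|x|)\,\mathbf e_3\times x$. Then
\[
\rho=0,\quad u_j=-q_j\mathbf A,\quad \bar E=-\pa_t\mathbf A,\quad
B=\na\times\mathbf A
\]
solves the linearization of \eqref{EM} at the stationary state whenever
$\pa_t^2\mathbf A-\Delta\mathbf A+\omega^2(x)\mathbf A=0$. Assume that
$\sum_jM_jq_j^3/c_j^2\ne0$. Take $\Phi=\pm\delta\jx^{-a}$ with $0<a<2$, and
define $n_b$ by \eqref{ell}. For one choice of sign and all small $\delta>0$,
we have $\omega^2(\infty)-\omega^2(x)\gtrsim\delta\jx^{-a}$. Testing on
dilates of a field supported in $A_2$ shows that $-\Delta+\omega^2(x)$ has an
eigenvalue below $\omega^2(\infty)$ on such fields. Thus the linearized
equations have time-periodic solutions of finite energy, although
$n_b-n_\infty=O(\delta\jx^{-a})$.

\section{Stability of the stationary solution}\label{sec3}

\subsection{Reformulation of the problem}
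Put $V_j=n_{j,st}-1$. By irrotationality,
$u_j\cdot\na u_j-q_ju_j\times B=\frac12\na|u_j|^2$. Hence $U$ solves
\begin{equation}\label{pert}
\left\{\begin{aligned}
&\pa_t\rho_j+\na\cdot u_j=-\na\cdot G_j,\\
&\pa_tu_j+c_j^2\na\rho_j-q_j\bar E=-\na K_j,\\
&\pa_t\bar E-\na\times B+\sum_jM_jq_ju_j=-\sum_jM_jq_jG_j,\\
&\pa_tB+\na\times\bar E=0,
\end{aligned}\right.
\end{equation}
where
\[
G_j=(V_j+\rho_j)u_j,\qquad
K_j=\tfrac12|u_j|^2+h_j(1+V_j+\rho_j)-h_j(1+V_j)-c_j^2\rho_j .
\]
The constraints become linear:
\begin{equation}\label{constr}
\na\cdot\bar E=\sum_jM_jq_j\rho_j,\qquad\na\times u_j+q_jB=0 .
\end{equation}
We call $U$ \emph{admissible} if it satisfies \eqref{constr}, and we
abbreviate \eqref{pert} as
\begin{equation}\label{abs}
\pa_tU+iH(D)U=F .
\end{equation}
The matrix $H(\xi)$ is Hermitian with respect to the form
\[
\sum_jM_j\big(c_j^2|\rho_j|^2+|u_j|^2\big)+|\bar E|^2+|B|^2 .
\]
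The operators $Z$ commute with $H(D)$ and with $P_\la$, and they preserve
admissibility.

Lemma \ref{lem:str} below provides numbers $\ell\ge4$ and $d\ge1$ that depend
only on $M_j,q_j,c_j$. We fix
\begin{equation}\label{param}
\theta=\frac{s}{2(d+2)},\qquad\eta=\frac{\theta}{4\ell},\qquad
\sigma=\frac12+\eta,\qquad N_1=\lfloor N/2\rfloor+2 .
\end{equation}
Note that $\eta<s$ and $N_1+6\le N$. On $[0,T]$ we define
\[
\|f\|_{LE}=\|\jx^{-\sigma}f\|_{L^2L^2},\qquad
\|f\|_{LE^*}=\|\jx^{\sigma}f\|_{L^2L^2},
\]
\[
\|f\|_X=\sup_{\la\in\mathbb D}\la^{-s}
\big(\|f_\la\|_{L^\infty L^2}+\la^{1/2}\|f_\la\|_{LE}\big),
\]
\[
\|f\|_Y=\sup_{\la\in\mathbb D}\la^{-s}\|f_\la\|_{LE},\qquad
\|f\|_S=\sup_{\la\in\mathbb D}\la^{d}\|\jx f_\la\|_{L^\ell L^\infty}.
\]
The quantity to be controlled is
\[
\cN(T)=\sum_{|\al|\le N}\big(\|Z^\al U\|_X+\|\na Z^\al U\|_X+\|Z^\al\rho\|_Y\big)
+\sum_{|\al|\le N_1}\|Z^\al U\|_S .
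\]

\begin{proposition}\label{prop}
There are $\delta_1>0$ and $C_1$, independent of $T$, with the following
property. If $U\in C([0,T];\cH)$ solves \eqref{pert}-\eqref{constr} and
$\delta+\cN(T)\le\delta_1$, then
\[
\cN(T)\le C_1\big(\varepsilon_0+(\delta+\cN(T))^{1/2}\cN(T)\big).
\]
\end{proposition}

\subsection{Linear estimates}
In this subsection $\sigma\in(\frac12,1)$ is arbitrary. We use Rellich's
theorem \cite[Chapter II, \S6]{KatoBook}: a Hermitian matrix depending
analytically on one real parameter has analytic eigenvalues and analytic
eigenprojections.

\begin{lemma}\label{lem:spec}
There are finitely many real functions $\tau_k=\pm\La_k$ and orthogonal
projections $\Pi_k(\xi)$ with $\Pi_kH=H\Pi_k=\tau_k(|\xi|)\Pi_k$, such that
$U=\sum_k\Pi_k(D)U$ for every admissible $U\in L^2$. They have the following
properties.
\begin{enumerate}
\item $|\pa^\al\Pi_k(\xi)|\ls|\xi|^{-|\al|}$, and $\Pi_k(D)$ commutes with $Z$.
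\item $\La_k$ is real analytic on $[0,\infty)$, positive on $(0,\infty)$, and
$\La_k''(r)\sim r^{-3}$ for large $r$.
\item Put $v_k(r)=1$ if $\La_k(0)=0$, and $v_k(r)=\min(r,1)$ if $\La_k(0)>0$.
Then $\La_k'\sim v_k$, and
$|\pa_\xi^\al\La_k(|\xi|)|\ls v_k(|\xi|)|\xi|^{1-|\al|}$ for $|\al|\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi=\big((\sqrt{M_j}\rho_j)_j,B\big)$. For an admissible solution of
\eqref{abs} with $F=0$, differentiation in time gives
\begin{equation}\label{KG}
\pa_t^2\phi-\mathsf C\Delta\phi+\mathsf M\phi=0 .
\end{equation}
Here $\mathsf C=\operatorname{diag}(c_1^2,\dots,c_J^2,1,1,1)$. The matrix
$\mathsf M$ is block diagonal, with blocks $yy^T$ and $|y|^2I_3$, where
$y_j=\sqrt{M_j}q_j$. In particular $\mathsf M$ is symmetric and nonnegative.

Let $\xi\ne0$, and let $\cV(\xi)$ be the subspace defined by \eqref{constr}.
A direct computation shows that $H(\xi)$ maps every vector into $\cV(\xi)$.
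An eigenvector in $\cV(\xi)$ has $\phi\neq0$. Indeed, if $\phi=0$, then
$\xi\cdot u_j=0$ and $\xi\times u_j=0$, so $u_j=0$, and the second equation of
\eqref{pert} gives $\bar E=0$. By \eqref{KG}, the square of its eigenvalue is
an eigenvalue of the positive matrix $|\xi|^2\mathsf C+\mathsf M$. Hence
$\cV(\xi)\cap\ker H(\xi)=\{0\}$, and $\cV(\xi)$ is the range of $H(\xi)$.

Apply Rellich's theorem to $r\mapsto H(r\mathbf e_3)$. Group together
identical eigenvalue branches and discard the zero branch. This gives
$\tau_k(r)$ and $\Pi_k(r\mathbf e_3)$, analytic for $r\in\R$. The projections
are also analytic in $1/r$ at infinity, because $H(r\mathbf e_3)/r$ is affine
in $1/r$. Outside a discrete set of $r$ they are spectral projections, so
they commute with the rotations about $\mathbf e_3$. By continuity this holds
for all $r$. We can therefore extend $\Pi_k$ to $\xi\ne0$ by rotation
covariance, and (1) follows.

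By analyticity, each $\tau_k$ equals $\pm\sqrt{\zeta(r^2)}$ on $(0,\infty)$,
where $\zeta(z)$ is an analytic eigenvalue branch of $z\mathsf C+\mathsf M$.
With $w$ a unit eigenvector, $\zeta'(z)=w\cdot\mathsf Cw\sim1$. Consequently
$\La_k^2\sim\zeta(0)+r^2$ and $\La_k'=r\zeta'(r^2)/\La_k\sim v_k$. Near $r=0$,
$\La_k$ is an analytic function of $r^2$ if $\zeta(0)>0$, and is $r$ times
such a function if $\zeta(0)=0$.

At infinity, $\zeta(z)/z$ is analytic in $1/z$. The block corresponding to
$B$ gives $\zeta=z+|y|^2$. In the other block the $c_j$ are distinct, so
first order perturbation theory gives $\zeta=c_j^2z+y_j^2+O(1/z)$ for some
$j$. In both cases $\La_k=ar+a'/r+O(r^{-3})$ with $a,a'>0$, and the expansion
can be differentiated. This proves (2) and (3).
\end{proof}

The next estimate is a form of Kato smoothing. Notice that the density loses
no power of the frequency.

\begin{lemma}\label{lem:LE}
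Let $U$ be an admissible solution of \eqref{abs}. Let $\la\in2^\Z$,
$\la_-=\min(\la,1)$, and $P_\la F=F'+F''$. Then
\begin{multline*}
\|P_\la U\|_{L^\infty L^2}+\la_-^{1/2}\|P_\la U\|_{LE}+\|P_\la\rho\|_{LE}\\
\ls\|P_\la U(0)\|+\|F'\|_{L^1L^2}+\la_-^{-1/2}\|F''\|_{LE^*}.
\end{multline*}
\end{lemma}

\begin{proof}
Fix $k$ and put $v=v_k(\la)\ge\la_-$. Let $S(t)=e^{-it\tau_k(|D|)}m(D)$, where
$m$ is a matrix symbol supported in $\la/4\le|\xi|\le4\la$ with
$|\pa^\al m|\ls\la^{-|\al|}$.

Let $R\ge R'\ge1$ and $t_0=CR/v$ with $C$ large. For $|t|\ge t_0$ and
$|x|\le2R$, the phase $x\cdot\xi-t\tau_k$ has gradient $\gtrsim v|t|$. Three
integrations by parts bound the kernel of $S(t)$ by $C(v|t|)^{-3}$. Therefore
\begin{equation}\label{tail}
\|1_{B_R}S(t)1_{B_{R'}}\|_{L^2\to L^2}\ls(RR')^{3/2}(v|t|)^{-3},
\qquad|t|\ge t_0 .
\end{equation}
Take $R'=R$, and use the trivial bound for $|t|\le t_0$. Then the operator
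norm has time integral $\ls R/v$. The same holds with $mm^*$ in place of $m$,
so the $TT^*$ argument gives
\begin{equation}\label{hom}
\|1_{B_R}S(t)f\|_{L^2L^2}\ls(R/v)^{1/2}\|f\| .
\end{equation}

We next show that
\begin{equation}\label{inh}
\Big\|1_{B_R}\int_{t'<t}S(t-t')1_{B_{R'}}f(t')\,dt'\Big\|_{L^2L^2}
\ls\frac{(RR')^{1/2}}{v}\|f\|_{L^2L^2}.
\end{equation}
The part $t-t'\ge t_0$ is handled by \eqref{tail} and Young's inequality. By
the dual of \eqref{hom}, the remaining part has $L^2$ norm at most
$C(R'/v)^{1/2}\|f\|_{L^2([t-t_0,t];L^2)}$ at time $t$. Squaring and
integrating in $t$ gives a factor $t_0^{1/2}$, and \eqref{inh} follows. The
same proof applies to the integral over $t'>t$. By duality, \eqref{inh}
therefore also holds for $R<R'$.

Since $\sigma>\frac12$, we may sum over dyadic $R$ and $R'$. For
$W(t)=S(t)W_0+\int_0^tS(t-t')(F'+F'')(t')\,dt'$ this yields
\begin{equation}\label{scalar}
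\|W\|_{L^\infty L^2}+v^{1/2}\|W\|_{LE}
\ls\|W_0\|+\|F'\|_{L^1L^2}+v^{-1/2}\|F''\|_{LE^*}.
\end{equation}
Apply this to $W=\Pi_kP_\la U$, taking for $m$ the symbol $\Pi_k$ times a
cutoff equal to $1$ on the support of $P_\la$. This proves the first two
bounds. It also proves the bound for $\rho$ whenever $v=1$.

In the remaining case, $\La_k(0)>0$ and $\la<1$. On the range of $\Pi_k$ we
have $\tau_k\rho_j=\xi\cdot u_j$. So the $\rho$ components of $m$ are $\la$
times symbols of the same class, and this factor absorbs
$v^{-1/2}=\la^{-1/2}$.
\end{proof}

The following lemma is the only place where $\La_k''\not\equiv0$ is used.

\begin{lemma}\label{lem:str}
There are $\ell\in[4,\infty)$ and $d\ge1$, depending only on $M_j,q_j,c_j$,
such that every admissible solution of \eqref{abs} satisfies, for
$\la\in2^\Z$,
\[
\|\jx P_\la U\|_{L^\ell L^\infty}\ls(\la^{-d}+\la^2)\sum_{|\beta|\le3}
\big(\|P_\la Z^\beta U(0)\|+\|P_\la Z^\beta F\|_{LE^*}\big).
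\]
\end{lemma}

\begin{proof}
Let $\tau=\tau_k$ and let $\chi\in C_c^\infty(0,\infty)$ be a fixed cutoff. We
first claim that there are $m\ge2$ and $d'\ge0$ with
\begin{equation}\label{1d}
\sup_{z\in\R}\Big|\int e^{izr-it\tau(r)}\chi(r/\la)^2dr\Big|
\ls(\la^{-2d'}+\la^{3/2})|t|^{-1/m}.
\end{equation}
We use van der Corput's lemma \cite[Chapter VIII]{Stein}: if
$|\varphi^{(i)}|\ge A$ on an interval, with $i\ge2$, then the integral of
$e^{i\varphi}\psi$ over it is $\ls A^{-1/i}(\|\psi\|_{L^\infty}+\|\psi'\|_{L^1})$.

For large $\la$, Lemma \ref{lem:spec}(2) bounds the left side of \eqref{1d} by
$C\min(\la,\la^{3/2}|t|^{-1/2})$. The analytic function $\tau''$ is not
identically zero. Hence $|\tau''(r)|\gtrsim r^a$ near $0$ for some $a\ge0$,
which gives the bound $C\min(1,\la^{-a/2}|t|^{-1/2})$ for small $\la$. The
remaining compact range of $r$ is a finite union of intervals, on each of
which one derivative $\tau^{(i)}$ with $2\le i\le m$ stays away from zero.
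This proves \eqref{1d}, and we take the same $m,d'$ for all $k$.

Put $\ell=2m$. For a scalar function $f$ with Fourier support in
$\la/2\le|\xi|\le2\la$, let
\[
w_f(t,z,\omega)=\int_0^\infty e^{izr-it\tau(r)}\hat f(r\omega)\,r\,dr,
\qquad\omega\in\mathbb S^2 .
\]
By \eqref{1d}, $TT^*$ and the Hardy-Littlewood-Sobolev inequality, for each
$\omega$,
\[
\|w_f(\cdot,\cdot,\omega)\|_{L^\ell_tL^\infty_z}
\ls(\la^{-d'}+\la^{3/4})\|r\hat f(r\omega)\|_{L^2(dr)} .
\]
Rotations commute with the Fourier transform. The embedding
$H^2(\mathbb S^2)\subset L^\infty(\mathbb S^2)$ and Minkowski's inequality
therefore give
\begin{equation}\label{wf}
\big\|\sup_{z,\omega}|w_f|\big\|_{L^\ell_t}
\ls(\la^{-d'}+\la^{3/4})\sum_{|\beta|\le2}\|\Omega^\beta f\| .
\end{equation}

Now write
\[
e^{-it\tau}f(x)=c\int_0^\infty\!\!\int_{\mathbb S^2}
e^{irx\cdot\omega-it\tau(r)}\hat f(r\omega)\,r^2\,d\omega\,dr .
\]
This gives $|e^{-it\tau}f|\ls\sup_{z,\omega}|w_{|D|f}|$. Next use on
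$\mathbb S^2$ the coordinate $b=\omega\cdot x/|x|$ and the azimuth, and
integrate by parts in $b$. This produces the factor $(r|x|)^{-1}$. The
derivative $\pa_b$ is $(1-b^2)^{-1/2}$ times a combination of the $\Omega_k$
whose coefficients are bounded and independent of $r$. Since
$(1-b^2)^{-1/2}$ is integrable, we obtain
\[
|x|\,|e^{-it\tau}f(x)|\ls\sum_{|\beta|\le1}\sup_{z,\omega}|w_{\Omega^\beta f}| .
\]
Together with \eqref{wf}, this shows that
\[
\|\jx e^{-it\tau}f\|_{L^\ell L^\infty}
\ls(\la^{-d'}+\la^2)\sum_{|\beta|\le3}\|\Omega^\beta f\| .
\]

Apply this to the components of $\Pi_kP_\la U(0)$ and of
$\int_0^Te^{it'\tau}\Pi_kP_\la F(t')\,dt'$. The $Z^\beta$ derivatives of the
latter are estimated in $L^2$ by \eqref{scalar}, at the cost of
$\la_-^{-1/2}$. This proves the required bound, with $d=d'+1$, for the
Duhamel integral taken over all of $[0,T]$. The Christ-Kiselev lemma
\cite{CK} states that an integral operator which is bounded between Banach
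space valued $L^2_t$ and $L^\ell_t$, with $\ell>2$, remains bounded, with a
comparable norm, when its kernel is restricted to $t'<t$. This finishes the
proof.
\end{proof}

\subsection{Estimates on the source terms}
We now assume the hypotheses of Proposition \ref{prop}, and write
$\cN=\cN(T)$. A \emph{top factor} is a component of $Z^\al U$ or
$\na Z^\al U$ with $|\al|\le N$. A \emph{low factor} is a component of
$Z^\al U$ with $|\al|\le N_1$. Up to three further vector fields applied to a
low factor give a combination of top factors. Set
\[
\bU=\sum_{|\al|\le N}\big(|Z^\al U|+|\na Z^\al U|\big),\qquad
\bu=\sum_{|\al|\le N_1}|Z^\al U|,
\]
\[
\bv=\delta\jx^{-2-2s},\qquad\bQ=(\bu+\bv)\bU .
\]
Then $\|\bU\|_{L^\infty L^2}\ls\cN$, and $\bu\ls\cN$ by Sobolev embedding.
Theorem \ref{thm:stat} gives $|Z^\al V_j|\ls\bv$ for $|\al|\le N+2$.

Let $\Psi$ be a smooth function of $(V,\na V,\na^2V,U,\na U)$ that vanishes
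when $U=\na U=0$ and has zero differential at the origin. Then
\begin{equation}\label{pw}
|Z^\al\Psi|\ls\bQ,\qquad|\al|\le N .
\end{equation}
Indeed, each term given by the chain rule contains at least two factors, one
of which involves $U$, and at most one factor carries more than $N/2$ of the
vector fields. In particular \eqref{pw} applies to $G_j$, $K_j$, their
gradients, and $F$.

We need three elementary inequalities. Integrating
$\pa_r\|f(r\,\cdot)\|^2_{L^2(\mathbb S^2)}$ from $r$ to infinity gives the
trace inequality
$r^2\|f(r\,\cdot)\|^2_{L^2(\mathbb S^2)}\le2\|f\|\,\|\na f\|$. With
Bernstein's inequality for $r\le1$, this yields
\begin{equation}\label{tr}
\sup_r\,\langle r\rangle\|f_\la(r\,\cdot)\|_{L^2(\mathbb S^2)}
\ls\la^{1/2}\|f_\la\|,\qquad\la<1 .
\end{equation}
Sobolev embedding on $\mathbb S^2$, and on $B_2$ when $\la=1$, then gives for
every low factor $f$
\begin{equation}\label{sup}
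\|\jx f_\la\|_{L^\infty L^\infty}\ls\la^{1/2+s}\cN,\qquad\la\in\mathbb D .
\end{equation}
Finally, for $\la<1$ and $\sigma\le\sigma'<\frac32$,
\begin{equation}\label{bern}
\|\jx^{-\sigma'}f_\la\|\ls\la^{\sigma'-\sigma}\|\jx^{-\sigma}f_\la\|,\qquad
\|\jx^{\sigma}f_\la\|\ls\la^{\sigma'-\sigma}\|\jx^{\sigma'}f\| .
\end{equation}
To see this, let $\widetilde P_\la$ be a smooth frequency cutoff with
$\widetilde P_\la P_\la=P_\la$. On $|x|\le1/\la$ we have
$|\widetilde P_\la f|\ls\la^{3/2-\sigma}\|\jx^{-\sigma}f\|$. On $|x|\ge1/\la$
we have $\jx^{-\sigma'}\ls\la^{\sigma'-\sigma}\jx^{-\sigma}$. Hence
$\|\jx^{-\sigma'}\widetilde P_\la f\|\ls\la^{\sigma'-\sigma}\|\jx^{-\sigma}f\|$.
This and its dual imply \eqref{bern}.

The next lemma is the central estimate: all source terms lie in the dual of
the local energy space.

\begin{lemma}\label{lem:prod}
We have
\begin{equation}\label{loc}
\|\jx^{-1}\bU\|_{L^2L^2}\ls\cN,
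\end{equation}
\begin{equation}\label{Q}
\|\bQ\|_{LE^*}+\|\bQ\|_{L^\infty L^2}\ls(\delta+\cN)\cN .
\end{equation}
\end{lemma}

\begin{proof}
For a top factor $f$, \eqref{bern} with $\sigma'=1$ gives
$\|\jx^{-1}f_\la\|_{L^2L^2}\ls\la^{s-\eta}\cN$. Summing in $\la$ proves
\eqref{loc}. It follows that
\begin{equation}\label{vU}
\|\jx^{1+2s}\bv\bU\|_{L^2L^2}\ls\delta\cN .
\end{equation}
The $L^\infty L^2$ bound in \eqref{Q} is clear. It remains to estimate $fg$ in
$LE^*$, where $f$ and $g$ are top factors and one of them is low. Let
$\mu_1,\mu_2\in\mathbb D$ and $\mu_*=\min(\mu_1,\mu_2)$. We bound
$f_{\mu_1}g_{\mu_2}$ on $A_R$ in two ways.

\emph{First bound.} By symmetry, suppose that $f$ is low. Let
$1/\ell'=1/2-1/\ell$. The $S$ norm gives
$\|1_{A_R}f_{\mu_1}\|_{L^\ell L^\infty}\ls R^{-1}\mu_1^{-d}\cN$. Interpolation
between the two parts of the $X$ norm gives
\[
\|1_{A_R}g_{\mu_2}\|_{L^{\ell'}L^2}\ls(R^\sigma\mu_2^{-1/2})^{2/\ell'}\cN
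\le R^{1/2-1/\ell+\eta}\mu_2^{-1/2}\cN .
\]
Consequently
\begin{equation}\label{I}
\|1_{A_R}f_{\mu_1}g_{\mu_2}\|_{LE^*}\ls R^{2\eta-1/\ell}\mu_*^{-d-1/2}\cN^2 .
\end{equation}

\emph{Second bound.} Put $[f_\mu]=\sum_{|\beta|\le2}\|\Omega^\beta f_\mu\|_{LE}$
if $f$ is low, and $[f_\mu]=\|f_\mu\|_{LE}$ otherwise. Then
\begin{equation}\label{br}
[f_\mu]\ls\mu^{s-1/2}\cN\ \text{ in general},\qquad
[f_\mu]\ls\mu^s\cN\ \text{ if }f=Z^\al\rho_j,\ |\al|\le N .
\end{equation}
Assume that $g$ is low or that $\mu_2<1$. On each sphere we place the low
factor in $L^\infty(\mathbb S^2)$ and the other one in $L^2(\mathbb S^2)$. We
estimate $g_{\mu_2}$ uniformly in $t$ and $r$, by \eqref{sup} if $g$ is low
and by \eqref{tr} otherwise. Since $2\sigma-1=2\eta$, this gives
\begin{equation}\label{II}
\|1_{A_R}f_{\mu_1}g_{\mu_2}\|_{LE^*}
\ls R^{2\eta}\mu_2^{1/2+s}[f_{\mu_1}]\,\cN .
\end{equation}

Suppose now that the right side of \eqref{II} is $\ls R^{2\eta}\Gamma\cN^2$ for
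some $\Gamma\ge\mu_*$. Take the geometric mean of \eqref{I} and \eqref{II} with
weights $\theta$ and $1-\theta$. By \eqref{param}, the result is at most
\[
CR^{2\eta-\theta/\ell}\,\Gamma\mu_*^{-\theta(d+2)}\cN^2
=CR^{-2\eta}\,\Gamma\mu_*^{-s/2}\cN^2 .
\]
This is summable over dyadic $R$, so
\begin{equation}\label{III}
\|f_{\mu_1}g_{\mu_2}\|_{LE^*}\ls\Gamma\mu_*^{-s/2}\cN^2 .
\end{equation}
For each pair of frequencies, label the factors so that $\mu_2\le\mu_1$, and
so that $g$ is low if $\mu_1=\mu_2=1$. Then \eqref{II} applies, and by
\eqref{br} we may take $\Gamma=\mu_*^{2s}$. The bound $\mu_*^{3s/2}\cN^2$ is
summable over $(\mu_1,\mu_2)\in\mathbb D^2$, and \eqref{Q} follows.
\end{proof}

At low frequency, Lemma \ref{lem:LE} requires more than \eqref{Q}. Here the
structure of the equations enters: the only source term that is not a
derivative is the current $G_j$, and its quadratic part contains a density.

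\begin{lemma}\label{lem:low}
For $\la<1$ and $|\al|\le N$, one can write $P_\la Z^\al F=F'+F''$ with
\begin{equation}\label{low}
\|F'\|_{L^1L^2}+\la^{-1/2}\|F''\|_{LE^*}\ls\la^s(\delta+\cN)\cN .
\end{equation}
\end{lemma}

\begin{proof}
For $\la>2^{-6}$ this follows from \eqref{pw} and \eqref{Q}, so let
$\la\le2^{-6}$. The terms $\na\cdot G_j$ and $\na K_j$ go into $F''$. Their
derivative yields a factor $\la$, so they contribute
$C\la^{1/2}\|\bQ\|_{LE^*}$. The term $V_ju_j$ also goes into $F''$. By
\eqref{vU} and \eqref{bern} with $\sigma'=1+2s$, it contributes
$C\la^{2s-\eta}\delta\cN$.

We are left with $Z^\al(\rho_ju_j)$. Its components are sums of products $fg$,
where $f=Z^\beta\rho_j$, $g$ is a component of $Z^{\beta'}u_j$, and one of
$f,g$ is low. We expand $P_\la(fg)=\sum P_\la(f_{\mu_1}g_{\mu_2})$.

\textbf{Case 1.} $\mu_2\le8\la$. The Fourier supports force
$\mu_1\le32\la$. By \eqref{br}, inequality \eqref{III} holds with
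$\Gamma=\mu_1^s\mu_2^{1/2+s}$. We put these terms into $F''$. They contribute
at most
\[
C\la^{-1/2}\sum_{\mu_1,\mu_2\ls\la}\mu_1^s\mu_2^{1/2+s}\mu_*^{-s/2}\cN^2
\ls\la^{3s/2}\cN^2 .
\]

\textbf{Case 2.} $\mu_2\ge16\la$. The Fourier supports force
$\mu_1\sim\mu_2$. Let $R_0=\la^{-s/(2\eta)}$, and split the product at
$|x|=R_0$.

The outer part goes into $F''$. By \eqref{param},
$R_0^{2\eta-1/\ell}=\la^{4(d+2)-s}$. So by \eqref{I}, the outer part
contributes at most
\[
C\la^{-1/2}R_0^{2\eta-1/\ell}\la^{-d-1/2}\cN^2\ls\la\cN^2 .
\]

The inner part goes into $F'$. The dual of \eqref{tr} is
\[
\|P_\la w\|\ls\la^{1/2}\int_0^\infty\langle r\rangle^{-1}
\|w(r\,\cdot)\|_{L^2(\mathbb S^2)}\,r^2dr .
\]
For $r\le R_0$ we have
$\langle r\rangle^{-1}\ls R_0^{2\eta}\langle r\rangle^{-2\sigma}$. Place the low
factor in $L^\infty(\mathbb S^2)$ and apply the Cauchy-Schwarz inequality in
$(t,r)$. By \eqref{br},
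\[
\|P_\la(1_{B_{R_0}}f_{\mu_1}g_{\mu_2})\|_{L^1L^2}
\ls\la^{1/2}R_0^{2\eta}[f_{\mu_1}][g_{\mu_2}]
\ls\la^{1/2-s}\mu_2^{2s-1/2}\cN^2 .
\]
Since $2s<\frac12$, the sum over $\mu_1\sim\mu_2\ge16\la$ is
$\ls\la^s\cN^2$.
\end{proof}

\subsection{A priori estimates}

\begin{proof}[Proof of Proposition \ref{prop}]
Put $\Theta=\varepsilon_0+(\delta+\cN)^{1/2}\cN$, and let $|\al|\le N$. We
prove $\cN\ls\Theta$ in five steps.

\medskip
\textbf{Step 1. Low frequencies.} Lemmas \ref{lem:LE} and \ref{lem:low},
applied to $Z^\al U$, show that for $\la<1$,
\begin{equation}\label{s1}
\|P_\la Z^\al U\|_{L^\infty L^2}+\la^{1/2}\|P_\la Z^\al U\|_{LE}
+\|P_\la Z^\al\rho\|_{LE}\ls\la^s\Theta .
\end{equation}
The same bound follows for $\na Z^\al U$. Let $\phi$ be as in \eqref{KG} and
put $\psi=Z^\al\phi$. Since $q_1B=-\na\times u_1$, the field $B$ gains a
factor $\la$ in \eqref{s1}. Therefore
\begin{equation}\label{s1b}
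\sum_{\la<1}\big(\|\psi_\la\|_{L^\infty L^2}+\|\psi_\la\|_{LE}\big)\ls\Theta .
\end{equation}

\medskip
\textbf{Step 2. A second order system.} Fix $j$ and omit the index. Let
$D_t=\pa_t+u\cdot\na$. We have
\[
D_tn=-n\na\cdot u,\qquad
D_tu=q(\bar E+u\times B)-\na\big(h(n)-h(n_{st})\big).
\]
These imply
\[
D_t^2n=n\Delta\big(h(n)-h(n_{st})\big)-qn\na\cdot(\bar E+u\times B)
+n(\na\cdot u)^2+n\operatorname{tr}\big((\na u)^2\big).
\]
On the other hand,
\[
D_t^2n=\pa_t^2\rho+2u\cdot\na\pa_t\rho+u^ku^l\pa_k\pa_l\rho
+(D_tu)\cdot\na\rho+D_t(u\cdot\na V).
\]
For the magnetic field, \eqref{pert} and \eqref{constr} give
\[
\pa_t^2B-\Delta B+\sum_jM_jq_j^2B=\sum_jM_jq_j\na\times G_j .
\]
Substituting \eqref{constr} for $\na\cdot\bar E$, we find that each component
$\phi_a$ solves
\[
(\pa_t^2\phi-\mathsf C\Delta\phi+\mathsf M\phi)_a
=\gamma_a^{\mu\nu}\pa_\mu\pa_\nu\phi_a+\Psi_a .
\]
Here $\mu,\nu$ are summed over $0,\dots,3$, with $\pa_0=\pa_t$, and $\Psi_a$ is
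of the type covered by \eqref{pw}. The coefficients $\gamma_a$ vanish for the
components of $B$. For the $j$-th density they are
\[
\gamma^{00}=0,\qquad\gamma^{0k}=\gamma^{k0}=-u_j^k,\qquad
\gamma^{kl}=(p_j'(n_j)-c_j^2)\delta^{kl}-u_j^ku_j^l .
\]
In particular $|\gamma|+|\pa\gamma|\ls\bu+\bv$.

Applying $Z^\al$, we obtain
\begin{equation}\label{psi}
(\pa_t^2\psi-\mathsf C\Delta\psi+\mathsf M\psi)_a
=\gamma_a^{\mu\nu}\pa_\mu\pa_\nu\psi_a+\mathcal R_a,
\qquad|\mathcal R|\ls\bQ .
\end{equation}
To check the bound on $\mathcal R$, note that the commutator terms have the
form $Z^\beta\gamma\,\pa\na Z^{\beta'}\phi$, with $|\beta|+|\beta'|\le N$ and
$|\beta'|\le N-1$. Replace any time derivative by means of \eqref{pert}. If
$|\beta|\le N/2$, the two factors are bounded by $C(\bu+\bv)$ and $C\bU$.
Otherwise they are bounded by $C(\bU+\bv)$ and $C\bu$.

We also record that $|\psi|+|\pa\psi|\ls\bU$, and that
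\begin{equation}\label{psiN}
\big\||\psi|+|\pa\psi|\big\|_{LE}\ls\cN .
\end{equation}
Indeed, $\|\na Z^\al U\|_{LE}\ls\cN$, because the derivative makes the low
frequency sum converge. This controls $\na\psi$, $Z^\al B$ and $\pa_tZ^\al B$.
The $Y$ norm controls $Z^\al\rho$. Finally,
$\pa_tZ^\al\rho_j=-\na\cdot Z^\al u_j+O(\bQ)$.

\medskip
\textbf{Step 3. Energy and local energy.} We multiply \eqref{psi} by
expressions $\mathcal L\psi=\mathcal X^\nu\pa_\nu\psi+\chi\psi$, sum over $a$,
and integrate over $[0,t]\times\R^3$. The functions $\mathcal X^\nu(x)$ and
$\chi(x)$ will be smooth, with all derivatives bounded, and the same for all
components. The computations are justified by mollification in $x$, since
$\gamma$ is Lipschitz.

For each component,
\begin{align*}
\gamma^{\mu\nu}\pa_\mu\pa_\nu\psi\,\mathcal L\psi
={}&\pa_\mu\big(\gamma^{\mu\nu}\pa_\nu\psi\,\mathcal L\psi\big)
-\tfrac12\pa_\kappa\big(\mathcal X^\kappa\gamma^{\mu\nu}\pa_\mu\psi\,\pa_\nu\psi\big)\\
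&+O\big((|\gamma|+|\pa\gamma|)\,|\pa\psi|\,(|\psi|+|\pa\psi|)\big).
\end{align*}
By \eqref{Q} and \eqref{psiN}, the right side of \eqref{psi} therefore
contributes at most
\begin{equation}\label{err}
C(\delta+\cN)\cN^2+C\|\bQ\|_{LE^*}\big\||\psi|+|\pa\psi|\big\|_{LE}\ls\Theta^2 .
\end{equation}

First take $\mathcal L=\pa_t$. Since $\mathsf M\ge0$, we get
$\|\pa\psi\|_{L^\infty L^2}\ls\Theta$. The high frequency part $\psi_1$ is
controlled by $\na\psi$, both in $L^\infty L^2$ and in $LE$. So \eqref{s1b}
gives $\|\psi\|_{L^\infty L^2}\ls\Theta$.

Next take the Morawetz multiplier
\[
\mathcal L=\na w\cdot\na+\tfrac12\Delta w,\qquad
w=\jx-\epsilon\jx^{1-2\eta};
\]
a weight of this kind appears in \cite{RT}. For a small fixed $\epsilon>0$,
\[
\na^2w\gtrsim\jx^{-2\sigma}I,\qquad\Delta^2w\le0 .
\]
To verify this, note that $\na^2\jx$ has tangential eigenvalue $\jx^{-1}$ and
radial eigenvalue $\jx^{-3}$, and that $\Delta^2\jx=-15\jx^{-7}$. For large
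$r=|x|$, the function $\jx^{1-2\eta}$ has radial second derivative comparable
to $-r^{-1-2\eta}$, tangential eigenvalue $O(r^{-1-2\eta})$, and bilaplacian
comparable to $r^{-3-2\eta}$. On a compact set it suffices to take $\epsilon$
small.

This operator $\mathcal L$ is skew-symmetric and commutes with the constant
symmetric matrix $\mathsf M$. Hence the mass term, which couples the species,
drops out. The left side of \eqref{psi} gives
\[
\Big[\int\pa_t\psi\cdot\mathcal L\psi\,dx\Big]_0^T
+\sum_a\mathsf C_{aa}\int_0^T\!\!\int
\Big(\na^2w(\na\psi_a,\na\psi_a)-\tfrac14\Delta^2w\,\psi_a^2\Big)dx\,dt .
\]
The boundary terms are $O(\Theta^2)$. By \eqref{err}, we get
$\|\na\psi\|_{LE}\ls\Theta$. Then \eqref{s1b} gives $\|\psi\|_{LE}\ls\Theta$.

Finally take $\mathcal L=\jx^{-2\sigma}$. One integration by parts in $t$ and
one in $x$ give
$\|\pa_t\psi\|_{LE}^2\ls\|\na\psi\|_{LE}^2+\|\psi\|_{LE}^2+\Theta^2$.
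Altogether,
\begin{equation}\label{s3}
\big\||\psi|+|\pa\psi|\big\|_{L^\infty L^2}
+\big\||\psi|+|\pa\psi|\big\|_{LE}\ls\Theta .
\end{equation}

\medskip
\textbf{Step 4. Velocities and electric field.} By \eqref{pert} and
\eqref{constr},
\begin{align*}
\na\cdot Z^\al u_j&=-\pa_tZ^\al\rho_j+O(\bQ),&
\na\times Z^\al u_j&=-q_jZ^\al B,\\
\na\cdot Z^\al\bar E&=\sum_jM_jq_jZ^\al\rho_j,&
\na\times Z^\al\bar E&=-\pa_tZ^\al B .
\end{align*}
The gradient of a vector field is obtained from its divergence and curl by
Riesz transforms. So \eqref{s3} and \eqref{Q} imply
\[
\|\na Z^\al U\|_{L^\infty L^2}+\|\na Z^\al U\|_{LE}\ls\Theta .
\]
This controls the terms with $\la=1$ in all the $X$ and $Y$ norms. The other
terms were controlled in Step 1.

\medskip
\textbf{Step 5. The $S$ norm.} Let $|\al|\le N_1$, so that $|\al|+6\le N$.
Apply Lemma \ref{lem:str} to $Z^\al U$, and use \eqref{pw} and \eqref{Q}. For
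$\la<1$ this gives
\[
\|\jx P_\la Z^\al U\|_{L^\ell L^\infty}\ls\la^{-d}\Theta .
\]
For $\la\ge1$, three more derivatives of the data and of $F$ yield a factor
$\la^{-3}$. The bound is then $C\la^{-1}\Theta$, which is summable. Hence
$\|Z^\al U\|_S\ls\Theta$, and the proposition is proved.
\end{proof}

We can now prove global existence. The evolution equations in \eqref{EM} form
a symmetrizable hyperbolic system. By Kato's theorem \cite{Kato}, they have a
unique local solution with $U\in C([0,T];H^{N+1})$, and this solution
preserves the constraints. Applying $Z^\al$ gives a linear symmetrizable
system for $Z^\al U$, with commutator terms in which all factors but one are
of low order. The usual $H^1$ energy estimate, justified by taking difference
quotients along rotations, shows that $U\in C([0,T];\cH)$ for a time that
depends only on a small upper bound for $\|U_0\|_\cH$. The same vector fields
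are propagated in \cite{DIP,IL}.

On the interval of existence, $\cN(T)$ is finite and continuous in $T$.
Indeed, $\bv\in L^2$, so \eqref{pw} shows that $Z^\al F$ is locally bounded in
time with values in $L^1$. Thus $\|P_\la Z^\al F\|\ls\la^{3/2}$ locally in
time. Hence the functions $t\mapsto\la^{-s}P_\la Z^\al U(t)$, $\la<1$, are
locally bounded and Lipschitz in $L^2$, uniformly in $\la$. The time
integrals in $\cN$ have integrands that are locally bounded uniformly in
$\la$; for the $S$ norm this follows as in \eqref{sup}. Also
$\cN(0)\ls\varepsilon_0$.

Proposition \ref{prop} and a continuity argument now show that, for
$\delta_0$ small enough,
\begin{equation}\label{final}
\cN(T)\ls\varepsilon_0
\end{equation}
throughout the interval of existence. The solution is therefore global for
$t\ge0$ and satisfies \eqref{main1}. Negative times follow from the symmetry
$(t,u_j,B)\mapsto(-t,-u_j,-B)$.

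\section{Decay in time and scattering for the nonlinear system}\label{sec4}

By time reversal it suffices to consider $t\ge0$. We use \eqref{final} with
$T=\infty$. The bound for the first sum in \eqref{main2} is \eqref{loc}.

Let $f$ be a low factor. By \eqref{final} and \eqref{sup},
\[
\|\jx f_\la\|_{L^\ell L^\infty}\ls\la^{-d}\varepsilon_0,\qquad
\|\jx f_\la\|_{L^\infty L^\infty}\ls\la^{1/2}\varepsilon_0 .
\]
With $\ell_1=(2d+2)\ell$, interpolation gives
\[
\|\jx f_\la\|_{L^{\ell_1}L^\infty}\ls\la^{1/(4d+4)}\varepsilon_0 .
\]
Summing over $\la\in\mathbb D$ completes the proof of \eqref{main2}.

For $|\al|\le N/2$, equations \eqref{pert} and \eqref{sup} give
$\jx|\pa_tZ^\al U|\ls\jx\bu\ls\varepsilon_0$. So the function
$t\mapsto\|\jx Z^\al U(t)\|_{L^\infty}$ is Lipschitz. It also belongs to
$L^{\ell_1}(0,\infty)$, and therefore tends to zero. This is \eqref{main3}.

Finally, put $W(t)=e^{itH(D)}U(t)$, and let $|\al|\le N$. For each
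$\la\in2^\Z$ and $t<t'$, estimate \eqref{scalar} on $[t,t']$ gives
\[
\|P_\la Z^\al(W(t')-W(t))\|\ls\min(\la,1)^{-1/2}
\|\jx^\sigma Z^\al F\|_{L^2([t,t'];L^2)} .
\]
By \eqref{pw} and \eqref{Q}, the right side tends to zero as $t\to\infty$.
Moreover \eqref{main1} gives, uniformly in $t$,
\[
\|P_\la Z^\al W(t)\|\ls\min(\la^s,\la^{-1})\,\varepsilon_0 ,
\]
which is summable in $\la$. Hence $W(t)$ has a limit $W_+$, and
$Z^\al W(t)\to Z^\al W_+$ in $L^2$ for all $|\al|\le N$. The limit is
admissible, and \eqref{main4} holds with $U^+(t)=e^{-itH(D)}W_+$. The proof of
Theorem \ref{thm:main} is complete. \qed

\end{document}
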